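\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[textwidth=15.7cm,textheight=22.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\n}{\mathcal N}
\newcommand{\m}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Fl}{Fl}

\title{A Gagliardo formula for traces of Sobolev maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
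\subjclass[2020]{58D15 (46E35, 55S35)}

\begin{document}

\begin{abstract}
Let $\n$ be a compact Riemannian manifold and let $1<p<m$. When $p$ is not an integer, we prove that the least $\dot W^{1,p}$ energy needed to extend a map $u\colon\partial\R^m_+\to\n$ to $\R^m_+$ is comparable to an explicit integral, over all $\lfloor p\rfloor$--dimensional coordinate cubes, of the weighted energy needed to fill in the restriction of $u$ to the boundary of the cube. The constants do not depend on $\n$. In particular, traces can be recognized from their $\lfloor p\rfloor$--dimensional slices. For every integer $p$ with $2\le p\le m-2$, we show that even the slices by coordinate hyperplanes do not suffice.
\end{abstract}

\maketitle

\section{Introduction}

Let $\n\subset\R^\nu$ be a compact Riemannian manifold, let $1<p<m$, and write
\[
 n=m-1,\qquad k=\lfloor p\rfloor,\qquad \R^m_+=\R^n\times(0,\infty).
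\]
The homogeneous Sobolev space $\dot W^{1,p}(\R^m_+,\n)$ consists of the weakly differentiable maps $U\colon\R^m_+\to\n$ with $DU\in L^p$. The \emph{extension energy} of a Borel map $u\colon\R^n\to\n$ is
\[
 \E(u)=\inf\Bigl\{\int_{\R^m_+}|DU|^p : U\in\dot W^{1,p}(\R^m_+,\n),\ \tr U=u\Bigr\}\in[0,\infty].
\]
For real-valued functions, E.~Gagliardo \cite{Ga} proved that this quantity is comparable to
\begin{equation}\label{eq:gagliardo}
 \sum_{l=1}^n\int_0^\infty\int_{\R^n}\frac{|u(a+re_l)-u(a)|^p}{r^p}\dif a\dif r ,
\end{equation}
which is one of the equivalent forms of the energy of $\dot W^{1-1/p,p}(\R^n)$.

For maps into $\n$, the finiteness of \eqref{eq:gagliardo} is necessary but not sufficient. There are \emph{topological obstructions} when $\pi_{k-1}(\n)$ is nontrivial \cite{HL,BD}, and \emph{analytical obstructions}, which affect even strong limits of smooth maps \cite{Be,MiVS}. J.~Van Schaftingen \cite{VS1} showed that \eqref{eq:gagliardo} describes the traces exactly when $\pi_1(\n),\dots,\pi_{k-2}(\n)$ are finite and $\pi_{k-1}(\n)$ is trivial. When $p\notin\N$ and $\pi_1(\n),\dots,\pi_{k-1}(\n)$ are finite, he identified the traces with the strong limits of smooth maps.

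For a general target, T.~Isobe \cite{Is} described the traces through a Ginzburg--Landau relaxation in $m$ dimensions. K.~Mazowiecka and J.~Van Schaftingen \cite[Theorem 1.1]{MVS} then gave a characterization by lower-dimensional tests. It requires a summable function $w$ on $\R^n$ such that, for every finite homogeneous $k$--dimensional simplicial complex $\Sigma$, every $(k-1)$--dimensional subcomplex $\Sigma_0$ and every Lipschitz map $\sigma$ from $\Sigma$ to the closed half-space with $\sigma(\Sigma_0)\subset\R^n$, the map $u\circ\sigma|_{\Sigma_0}$ extends to $\Sigma$ with an energy controlled by $\int_{\Sigma_0}w\circ\sigma$. Equivalently, $u$ must extend with a uniform bound to the whole $k$--skeleton of arbitrarily fine grids of $\R^m_+$. In either form, one has to solve extension problems on complexes of unbounded complexity. As is pointed out in \cite{VS2}, this is far more intricate than Gagliardo's condition, which involves only pairs of points.

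We show that a single cube is enough when $p\notin\N$. Let $Q=[0,1]^k$ and $d(y)=\dist(y,\partial Q)$. Given $\alpha>0$, define the \emph{filling energy} of $f\colon\partial Q\to\n$ by
\[
 \F(f)=\inf\Bigl\{\int_Q|DV|^p\,d^\alpha : V\in W^{1,1}(Q,\n),\ \tr V=f\Bigr\}.
\]
Let $\mathcal I$ be the finite set of linear maps $\iota\colon\R^k\to\R^n$ that send the canonical basis to distinct canonical basis vectors, and put $u_{\iota,a,r}(y)=u(a+r\iota y)$ for $y\in\partial Q$. For $\Omega\subset\R^n$ open, we set
\begin{equation}\label{eq:G}
 \G(u,\Omega)=\sum_{\iota\in\mathcal I}\ \iint\limits_{a+r\iota(Q)\subset\Omega}\frac{\F(u_{\iota,a,r})}{r^p}\dif a\dif r,
 \qquad \G(u)=\G(u,\R^n),
\end{equation}
where $a\in\R^n$ and $r>0$. When $1<p<2$ and $\alpha<p-1$, the set $\partial Q$ is a pair of points and $\F(f)$ is a constant multiple of $d_\n(f(0),f(1))^p$. Thus \eqref{eq:G} reduces to \eqref{eq:gagliardo}, written with the geodesic distance. We also consider the total extension energy of the $\ell$--dimensional slices,
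\[
 \mathcal S_\ell(u)=\sum_P\int_{P^\perp}\E(u|_{a+P})\dif a,
\]
where $P$ runs over the $\ell$--dimensional coordinate subspaces of $\R^n$, and $u|_{a+P}$ is extended to $(a+P)\times(0,\infty)$.

\begin{theorem}\label{th:main}
Assume that $1<p<m$, that $p\notin\N$, that $0<\alpha<p/\lfloor p\rfloor-1$ and that $\lfloor p\rfloor\le\ell\le m-1$. For every Borel map $u\colon\R^{m-1}\to\n$, the following statements are equivalent:
\begin{enumerate}[label=(\roman*)]
\item There exists $U\in\dot W^{1,p}(\R^m_+,\n)$ with $\tr U=u$.
\item $\G(u)<\infty$.
\item $\mathcal S_\ell(u)<\infty$.
\end{enumerate}
Moreover, $\E(u)$, $\G(u)$ and $\mathcal S_\ell(u)$ are comparable, with constants depending only on $m$, $p$ and $\alpha$.
\end{theorem}

No density $w$ has to be found in (ii), only affine images of one cube are tested, and the fillings of different cubes need not be related to each other in any way. The condition is unaffected by changing $u$ on a null set. Assertion (iii) with $\ell=\lfloor p\rfloor$ reduces the trace problem in any dimension to the lowest dimension $\lfloor p\rfloor+1$ that exceeds $p$.

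The range of $\alpha$ is empty when $p$ is an integer. The next result shows that the theorem itself fails for these exponents.

\begin{theorem}\label{th:integer}
Let $p$ be an integer with $2\le p\le m-2$. There exist a compact Riemannian manifold $\n$ and a Borel map $u\colon\R^{m-1}\to\n$, constant outside a bounded set, such that
\[
 \mathcal S_{m-2}(u)<\infty\qquad\text{and}\qquad\E(u)=\infty .
\]
\end{theorem}

Hence, for $1<p\le m-2$, traces into all compact manifolds can be recognized from their coordinate hyperplane slices if and only if $p\notin\N$. It also follows that, for an integer $p\ge2$, no replacement of $\F$ in \eqref{eq:G} gives a quantity $\G'$ comparable to $\E$ in every dimension. Indeed, if $\G'\le C\E$ for maps on $\R^p$, then Tonelli's theorem gives $\G'\le C'\mathcal S_p$ for maps on $\R^{p+1}$, so that $\G'$ is finite on a map that is not a trace. For integer exponents we thus do not replace the criterion of \cite{MVS}. We also do not decide whether a formula specific to the case $p=m-1$ exists, nor whether the range of $\alpha$ is optimal.

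In the proof of Theorem \ref{th:main}, we regard all the translates of $u$ at once as a single map with values in a space $L^p$, and we paste fillings along the skeleton of a Whitney decomposition. Two fillings can be joined only where both coincide with $u$, and this is exactly where the weight $d^\alpha$ degenerates. The central step is a reparametrization that removes this degeneracy by crumpling the junctions. It uses the packing of small discs introduced by A.~Lytchak, S.~Wenger and R.~Young for H\"older extensions \cite{LWY}, and it is in the spirit of the snowflake maps of G.~David and T.~Toro \cite{DT}. The averaging over perturbations and the homogeneous extension are adapted from \cite{MVS}. For Theorem \ref{th:integer}, the upper bound rests on the mechanism behind the quadratic isoperimetric inequality in the five-dimensional Heisenberg group \cite{Al,OS,Yo}. The lower bound is a weak limit argument for differential forms, of the kind used in \cite{We,BM}.

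We finally state the counterpart of Theorem \ref{th:main} on a compact $m$--dimensional Riemannian manifold $\m$ with boundary. Fix finitely many bi-Lipschitz charts $\varphi_i\colon\Omega_i\to\partial\m$, defined on open cubes of $\R^n$, whose images cover $\partial\m$. Fix also a triangulation of $\m$, with skeletons $\m^j$, an isometric embedding $\partial\m\subset\R^\mu$, and the nearest-point retraction $\Pi$ of a small $\delta$--neighborhood of $\partial\m$.

\begin{theorem}\label{th:global}
Let $p$ and $\alpha$ be as in Theorem \ref{th:main}. A Borel map $u\colon\partial\m\to\n$ is the trace of a map in $\dot W^{1,p}(\m,\n)$ if and only if the following two conditions hold:
\begin{enumerate}[label=(\alph*)]
\item $\sum_i\G(u\circ\varphi_i,\Omega_i)<\infty$.
\item For a set of $\xi\in B_\delta\subset\R^\mu$ of positive measure, the map $u\circ\Pi(\cdot+\xi)$ on $\m^{k-1}\cap\partial\m$ is homotopic in $\mathrm{VMO}$ to the restriction of a continuous map from $\m^k$ to $\n$.
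\end{enumerate}
The sum in {\rm(a)} is comparable to the least energy of an extension of $u$ to $\partial\m\times[0,1)$.
\end{theorem}

Condition (b) is the topological condition of Isobe \cite{Is}, in the form given in \cite{VS2}.

\section{The case of half-spaces}

Throughout this section, $p$ and $\alpha$ are as in Theorem \ref{th:main}, and constants depend only on $m$, $p$ and $\alpha$. If $k<q<p/(1+\alpha)$, H\"older's inequality gives $\|DV\|_{L^q(Q)}^p\le C\int_Q|DV|^pd^\alpha$. By Morrey's embedding, the maps $V\colon Q\to\n$ whose weighted energy is at most a given number form a compact subset of $C(Q,\n)$. Consequently the infimum $\F(f)$ is attained when it is finite, $\F$ is lower semicontinuous on $L^1(\partial Q,\n)$, and the integrand in \eqref{eq:G} is Borel. Similarly, $\E$ is lower semicontinuous for local convergence in measure, so that $\mathcal S_\ell$ is well defined.

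\subsection{From the extension to the fillings}
We first prove that (i) implies (ii).

\begin{proposition}\label{pr:necessary}
Let $\Omega$ be an open cube of side $R$, or let $\Omega=\R^n$ and $R=\infty$. If $u$ is the trace on $\Omega$ of $U\in\dot W^{1,p}(\Omega\times(0,R),\n)$, then
\[
 \G(u,\Omega)\le C\int_{\Omega\times(0,R)}|DU|^p .
\]
\end{proposition}

\begin{proof}
Fix $\iota$ and $r$, and let $V_a(y)=U(a+r\iota y,rd(y))$. The image of the Lebesgue measure of $Q$ under $d$ has a bounded density. Approximating $U$ by smooth functions in $W^{1,1}$, locally up to the boundary, we therefore find that for almost every $a$ with $a+r\iota(Q)\subset\Omega$, the map $V_a$ belongs to $W^{1,1}(Q,\n)$, has the trace $u_{\iota,a,r}$, and satisfies $|DV_a(y)|\le Cr|DU(a+r\iota y,rd(y))|$. The change of variables $(x,t)=(a+r\iota y,rd(y))$ for fixed $y$ gives
\[
 \G(u,\Omega)\le C\int_Qd(y)^{\alpha-1}\dif y\int_{\Omega\times(0,R)}|DU|^p,
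\]
and the first integral is finite since $\alpha>0$.
\end{proof}

\subsection{A reparametrization of cubical complexes}
For a map $G$ between metric spaces, we write $\lip G(z)=\limsup_{z'\to z}\dist(G(z'),G(z))/\dist(z',z)$. If $\lip G\le L$ everywhere on a convex set, then $G$ is $L$--Lipschitz there. If $G$ is $L$--Lipschitz on each of finitely many closed sets, then $\lip G\le L$ on their union.

Let $K$ be a locally finite cubical complex of dimension at most $k$. Each of its cubes is identified with some $[-1,1]^j$, and these identifications agree on common faces up to symmetries. Given $\beta>0$, the function
\[
 \omega(z)=\prod_{l=1}^j|z_l|^{-\beta}\in[1,\infty]
\]
is well defined on $K$.

\begin{lemma}\label{le:crumpling}
If $0<\beta<1/k$, there exist a continuous map $\Phi\colon K\to K$, sending each cube into itself, and a constant $C=C(k,\beta)$ with the following property. If $G$ is a continuous map from a cube of $K$ to a Banach space and $\lip G\le\omega$, then $G\circ\Phi$ is $C$--Lipschitz on that cube.
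\end{lemma}

\begin{proof}
\textsc{Step 1. Subdivision.}
Let $\Lambda\ge3$ be an odd integer, to be fixed below, and let $K_i$ be the subdivision of $K$ into cubes of side $2\Lambda^{-i}$. For a face $R$ of $K_i$, of any dimension, put $\omega_R=\min_R\omega$. We call $R$ \emph{critical} if it meets $\{\omega=\infty\}$. The faces of $K_{i+1}$ that lie in $R$ and have the same dimension are its \emph{children}.

Each factor of $R$ is either the central interval $[-\Lambda^{-i},\Lambda^{-i}]$, or a point or an interval that avoids $0$ and on which $|z_l|$ varies by a factor at most $3$. Since $k\beta<1$, it follows that
\begin{equation}\label{eq:weights}
 \begin{aligned}
 \omega&\le3\omega_R&&\text{on $R$, if $R$ is not critical},\\
 \omega_S&\le3\omega_R&&\text{if $S\subset R$ is a face of $K_i$},\\
 \omega_S&\le\Lambda\omega_R&&\text{if $S\subset R$ is a face of $K_{i+1}$}.
 \end{aligned}
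\end{equation}

Let $R$ be critical and $j$--dimensional, and rescale it to $[-1,1]^j$. Its children $R_b$ have the centers $2b/\Lambda$, where $b\in\Z^j$ and $|b_l|<\Lambda/2$. They satisfy
\[
 \frac{\omega_{R_b}}{\Lambda\,\omega_R}\le\lambda_b:=\frac3\Lambda\prod_{l=1}^j\Bigl(\frac{2|b_l|+1}{\Lambda}\Bigr)^{-\beta}.
\]
If $R_b$ is critical, then some $b_l$ vanishes. Since $j\beta<1$,
\[
 \sum_{R_b\text{ critical}}\lambda_b^j\le3^jj\,\Lambda^{j\beta-1}\Bigl(\frac1\Lambda\sum_{|c|<\Lambda/2}\Bigl(\frac{2|c|+1}\Lambda\Bigr)^{-j\beta}\Bigr)^{j-1}\le C\Lambda^{k\beta-1}.
\]
We fix $\Lambda$ so that the right-hand side is at most $8^{-k}$. Cubes with dyadic sides and total volume at most $1$ can be packed in the unit cube, by placing the largest first. We round each $\lambda_b$ up to a power of $2$, double it, pack cubes of these relative sides in the concentric cube $\frac12R$, and keep their concentric halves. This gives, for the critical children $R_b$, pairwise disjoint closed cubes $R_b^*$ in the interior of $\frac12R$, parallel to $R$, such that
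\begin{equation}\label{eq:packing}
 \frac{\operatorname{side}(R_b)}{\operatorname{side}(R_b^*)}\,\omega_{R_b}\le\omega_R .
\end{equation}
Only finitely many configurations are needed, up to similarity.

\smallskip
\textsc{Step 2. The map at one scale.}
We construct $\psi_i\colon K\to K$, sending each face of $K_i$ into itself and equal to the identity on the noncritical faces. On a critical $j$--face $R$, it will be $C_j$--Lipschitz, it will map each $R_b^*$ homothetically onto $R_b$, and it will map the rest of $R$ outside the interiors of the critical children.

By induction on $j$, assume that $\psi_i$ is defined on $\partial R$. Since it preserves the faces of $\partial R$, its linear homotopy to the identity stays in $\partial R$. We use this homotopy to define $\psi_i$ on $R\setminus\frac12R$, so that $\psi_i$ is the dilation by $2$ on the boundary of $\frac12R$. There is a diffeomorphism from $\frac12R$ onto $R$ that equals this dilation near the boundary and maps each $R_b^*$ homothetically onto $\frac12R_b$. For $j=1$ this is clear, since there is only one critical child. For $j\ge2$, one shrinks the cubes, moves them along disjoint paths and expands them again, by compactly supported flows. We compose this diffeomorphism with the Lipschitz map that dilates each critical $\frac12R_b$ onto $R_b$, projects $R_b\setminus\frac12R_b$ radially onto $\partial R_b$, and is the identity elsewhere. This defines $\psi_i$ on $\frac12R$, with $C_j$ depending only on $j$, $k$ and $\beta$.

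Since $\psi_i$ moves points by at most $2\sqrt k\Lambda^{-i}$, the maps $\psi_{N-1}\circ\dots\circ\psi_0$ converge uniformly to a continuous map $\Phi$ that sends each cube of $K$ into itself.

\smallskip
\textsc{Step 3. The Lipschitz estimate.}
Let $G_N$ be the map that agrees with $G$ at the vertices of $K_N$ and is multi-affine on its faces. On an edge $e$ of $K_N$, the weight $\omega$ is infinite at most at the midpoint, and the increment of $G$ is at most $\int_e\omega\le C|e|\omega_e$. By \eqref{eq:weights}, there is a constant $A_0$ such that $G_N$ is $A_0\omega_R$--Lipschitz on every face $R$ of $K_N$, and also on every noncritical face $R$ of $K_i$ with $i\le N$.

Put $A_j=\Lambda\max(C_j,1)A_{j-1}$ and $G_{N,i}=G_N\circ\psi_{N-1}\circ\dots\circ\psi_i$, with $G_{N,N}=G_N$. We claim that $G_{N,i}$ is $A_j\omega_R$--Lipschitz on every $j$--face $R$ of $K_i$. If $i=N$, or if $R$ is not critical, then $G_{N,i}=G_N$ on $R$ and the claim holds. Otherwise we use downward induction on $i$ and write $G_{N,i}=G_{N,i+1}\circ\psi_i$. On $R_b^*$, the bound $A_j\omega_R$ follows from \eqref{eq:packing}. The closure of the rest of $R$ is mapped by $\psi_i$ into the union of the noncritical children of $R$ and of the $(j-1)$--faces of $K_{i+1}$ contained in $R$. On each of these, $G_{N,i+1}$ is $A_{j-1}\Lambda\omega_R$--Lipschitz, by the induction hypothesis and \eqref{eq:weights}. Hence $\lip G_{N,i}\le A_j\omega_R$ on all of $R$, which proves the claim.

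For $i=0$ we have $\omega_R=1$. Thus $G_{N,0}$ is $A_k$--Lipschitz, and it converges uniformly to $G\circ\Phi$.
\end{proof}

\subsection{From the fillings to the half-space}
We now prove a local version of the implication from (ii) to (i).

\begin{proposition}\label{pr:sufficient}
Let $R>0$, let $\Omega=(-30R,30R)^n$, and let $u\colon\Omega\to\n$ be a Borel map with $\G(u,\Omega)<\infty$. There exists $U\in W^{1,p}((-R,R)^n\times(0,R),\n)$ with trace $u$ on $(-R,R)^n$ such that $\int|DU|^p\le C\,\G(u,\Omega)$.
\end{proposition}

\begin{proof}
By scaling we assume that $R=1$. We put $\beta=(1+\alpha)/p$, so that $\beta<1/k$.

\smallskip
\textsc{Step 1. Choice of the scales and of the fillings.}
Let $c(r)^p=\sum_\iota\int\F(u_{\iota,a,r})\dif a$, the integral being taken over the $a$ with $a+r\iota(Q)\subset\Omega$. Averaging over $r_0\in[2,6]$ with respect to $\dif r_0/r_0$, we find $r_0$ such that the numbers $r_i=3^{-i}r_0$ satisfy
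\begin{equation}\label{eq:scales}
 \sum_{i\ge-1}r_i^{1-p}c(r_i)^p\le\G(u,\Omega).
\end{equation}
Let $r$ be one of these numbers. The pairs $(a,V)$ such that $V\in C(Q,\n)$ is a minimizer for $\F(u_{\iota,a,r})$ form a Borel set. By the Jankov--von Neumann selection theorem \cite[Theorem 18.1]{Ke}, there is a Borel map $a\mapsto V_{\iota,a,r}\in C(Q,\n)$ that gives a minimizer for almost every $a$. We have
\begin{equation}\label{eq:e}
 \int_Qe_{\iota,r}\,d^\alpha\le c(r)^p,\qquad\text{where } e_{\iota,r}(y)=\int|DV_{\iota,a,r}(y)|^p\dif a .
\end{equation}
Moreover, for \emph{every} $y\in\partial Q$,
\begin{equation}\label{eq:boundary}
 V_{\iota,a,r}(y)=u(a+r\iota y)\qquad\text{for almost every }a .
\end{equation}
Indeed, this holds for almost every $y$ by Fubini's theorem, and both sides depend continuously on $y$ in $L^1(\mathrm da)$.

\smallskip
\textsc{Step 2. A cubical structure on the Whitney skeleton.}
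We decompose $D=[-r_0,r_0]^n\times(0,r_0]$ into the \emph{cells} $\tau\times\{r_i\}$ and $\tau\times[r_{i+1},r_i]$, where $i\ge0$ and $\tau\subset[-r_0,r_0]^n$ is a face of the grid with vertices $r_i\Z^n$. Let $W$ be the union of the cells of dimension at most $k$.

To turn this decomposition into a cubical complex, cut $[0,3]\times[0,2]$ into four convex quadrilaterals by joining $(1,1)$ to $(0,2)$, $(1,0)$ and $(2,1)$, and joining $(2,1)$ to $(2,0)$ and $(3,2)$. The bottom side is divided in three, and the other sides are not divided. Split the slab $\R^n\times[r_{i+1},r_i]$ into $n$ equal horizontal layers. In the $l$--th layer from the top, take the product of the grid of mesh $r_{i+1}$ in $x_1,\dots,x_{l-1}$, of the grid of mesh $r_i$ in $x_{l+1},\dots,x_n$, and of a row of rescaled copies of this pattern, of width $r_i$, in $(x_l,t)$.

These layers match, and they make $W$ a cubical complex. Each cell in $W$ is a subcomplex, and each horizontal cell is a single cube. Each cube has a multi-affine chart defined on $[-2,2]^j$. In the $i$--th slab these charts are uniformly bi-Lipschitz after division by $r_i$, and on horizontal cells they are similarities.

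In each chart we define
\[
 \delta_l(z)=\bigl||z_l|-1\bigr|,\qquad\delta(z)=\min\nolimits_l\delta_l(z),\qquad\Theta(z)_l=\max(-2,\min(2z_l,2)),
\]
with $\delta=1$ at the vertices. The function $\delta$ and the map $\Theta\colon W\to W$ do not depend on the chart. Let $Z=\{\delta=0\}$. The \emph{handle} of a cube $\sigma$ is the set of $z\in W\setminus Z$ for which $\Theta(z)$ lies in the relative interior of $\sigma$. The handles are open in $W$, they partition $W\setminus Z$, and their closures form a locally finite cover of $W$.

\smallskip
\textsc{Step 3. A map from the skeleton to $L^p$.}
We use the parameters
\[
 (h,\xi,\eta)\in\Xi=[-1,1]^n\times[-\tfrac12,\tfrac12]^n\times[\tfrac12,1]^k,
\]
with the normalized Lebesgue measure, and we write $\eta=(\eta',\eta_k)$. Let $T^i_\xi\colon\R^n\to\R^n$ act on the $l$--th coordinate by
\[
 r_i(j+s)\mapsto r_i\bigl(j+s+\xi_ls(1-s)\bigr),\qquad j\in\Z,\ s\in[0,1].
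\]
Define $\pi_\xi\colon D\to\R^n$ by $\pi_\xi(x,r_i)=T^i_\xi(x)$ and by affine interpolation in $t$. This map is $C$--Lipschitz, and it sends the cells $\tau\times\{r_i\}$ and $\tau\times[r_{i+1},r_i]$ into $\tau$.

Let $\sigma$ be a cube of $W$. Its relative interior lies in that of a unique cell, which is $\tau\times\{r_i\}$ or $\tau\times[r_{i+1},r_i]$. For $z$ in the closure of the handle of $\sigma$, we have $\pi_\xi(\Theta z)\in\tau$, and we define $G(z)\in L^p(\Xi,\n)$ by
\begin{equation}\label{eq:defG}
 G(z)(h,\xi,\eta)=V_{\iota,h+a,r}(y),
\end{equation}
where $\iota$, $r$, $a$ and $y=y(z,\xi,\eta)$ are chosen as follows.
\begin{itemize}
\item If $\dim\tau=k$, then $\sigma=\tau\times\{r_i\}$. We take $r=r_i$, write $\tau=a+r\iota(Q)$, and define $y$ by $\pi_\xi(\Theta z)=a+r\iota y$.
\item If $\dim\tau<k$, choose $\iota$ and $a_\tau\in\tau$ such that $\tau\subset a_\tau+r_i\iota([0,1]^{k-1}\times\{0\})$, and write $\pi_\xi(\Theta z)=a_\tau+r_i\iota(s,0)$. We take
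\[
 r=r_{i-1},\qquad a=a_\tau-r_i\iota(\eta',0),\qquad y=\tfrac13\bigl(s+\eta',\eta_k\delta(z)\bigr).
\]
\end{itemize}
All the cubes $h+a+r\iota(Q)$ lie in $\Omega$. By dominated convergence, \eqref{eq:defG} is continuous in $z$. In both cases, if $z\in Z$ then $y\in\partial Q$ and $a+r\iota y=\pi_\xi(\Theta z)$. Hence \eqref{eq:boundary} gives
\begin{equation}\label{eq:onZ}
 G(z)(h,\xi,\eta)=u\bigl(h+\pi_\xi(\Theta z)\bigr)\qquad\text{for }z\in Z .
\end{equation}
The definitions on different handles therefore agree, and $G\colon W\to L^p(\Xi,\n)$ is continuous.

\smallskip
\textsc{Step 4. The Lipschitz estimate.}
We work in the chart of a cube of the $i$--th slab. Fix $z\notin Z$, and use the notation attached to the handle that contains $z$. The map $y(\cdot,\xi,\eta)$ is $C$--Lipschitz on this handle. As a random variable of $(\xi,\eta)$, the point $y(z,\xi,\eta)$ satisfies $d(y)\ge\delta(z)/6$ and has a density bounded by $C\prod_l\delta_l(z)^{-1}$. Indeed, in the first case its coordinates are independent and uniformly distributed on intervals of length at least $\delta_l(z)/4$, which stay at distance at least $\delta_l(z)/4$ from $\{0,1\}$. In the second case, for each fixed $\xi$, it is uniformly distributed on a box of volume $6^{-k}\delta(z)$ contained in $\{d\ge\delta(z)/6\}$.

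Let $z'$ be close to $z$, and let $\rho=C|z-z'|\le\delta(z)/12$. Since $p>k$, Morrey's inequality gives
\[
 |V(y)-V(y')|^p\le C\rho^p\fint_{B_\rho(y)}|DV|^p\qquad\text{for }y'\in B_\rho(y).
\]
We apply it to $V=V_{\iota,h+a,r}$, and integrate first in $h$ and then in $(\xi,\eta)$. By \eqref{eq:e},
\[
 \|G(z)-G(z')\|_{L^p(\Xi)}^p\le C\rho^p\prod_l\delta_l(z)^{-1}\int_{\{d\ge\delta(z)/12\}}e_{\iota,r}
 \le C\rho^pc(r)^p\prod_l\delta_l(z)^{-1-\alpha}.
\]
Here $r\in\{r_{i-1},r_i,r_{i+1}\}$. With $L_i=c(r_{i-1})+c(r_i)+c(r_{i+1})$, we have thus proved that
\begin{equation}\label{eq:lipG}
 \lip G\le CL_i\prod_l\delta_l^{-\beta}.
\end{equation}
Now cut each $j$--cube of $W$ into $2^j$ cubes along the hyperplanes $z_l=0$, and use the coordinates $|z_l|-1\in[-1,1]$ on them. The product in \eqref{eq:lipG} becomes the weight $\omega$. Lemma \ref{le:crumpling} gives a map $\Phi\colon W\to W$ such that $\lip(G\circ\Phi)\le CL_i/r_i$ on the part of $W$ in the $i$--th slab, for the Euclidean distance.

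\smallskip
\textsc{Step 5. Homogeneous extension and choice of the parameters.}
Project radially from the centers of the cells onto their boundaries, successively in the dimensions $m,m-1,\dots,k+1$. This defines a retraction $\mathcal P$ onto $W$ that preserves the cells and is locally Lipschitz outside a locally finite union $T$ of polyhedra of dimension $m-k-1\le m-2$. The projection in a $j$--cell contributes the factor $\int_0^1s^{j-1-p}\dif s$ to the $p$--energy, and this is finite since $j\ge k+1>p$. Hence the mean of $(\lip\mathcal P)^p$ over each $m$--cell is at most $C$. By \eqref{eq:scales}, the map $\mathbf U=G\circ\Phi\circ\mathcal P$ satisfies
\begin{equation}\label{eq:lipU}
 \int_D(\lip\mathbf U)^p\le C\sum_{i\ge0}r_i^{1-p}L_i^p\le C\,\G(u,\Omega).
\end{equation}
The map $\Phi$ fixes the vertices of the subdivided complex, and the midpoints of its edges belong to $Z$. By \eqref{eq:onZ} and \eqref{eq:lipG}, for $(x,t)\notin T$ in the $i$--th slab,
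\begin{equation}\label{eq:traceU}
 \|\mathbf U(x,t)-u(x+h)\|_{L^p(\Xi)}\le CL_i+C\sup_{|b|\le Cr_i}\|u(x+b+\cdot)-u(x+\cdot)\|_{L^p([-1,1]^n)},
\end{equation}
where $u$ is extended by $0$ outside $\Omega$. The right-hand side tends to $0$ as $i\to\infty$, uniformly in $x$.

Represent $\mathbf U$ by a measurable map $D\times\Xi\to\n$, and denote by $U_\varpi$ its section at $\varpi=(h,\xi,\eta)$. Almost every line parallel to an axis avoids $T$. Hence, for every $D'$ compactly contained in the interior of $D$ and all small $s$,
\[
 \int_\Xi\int_{D'}\frac{|U_\varpi(\cdot+se_l)-U_\varpi|^p}{|s|^p}\dif\varpi\le\int_D(\lip\mathbf U)^p .
\]
By Fatou's lemma, the characterization of $W^{1,p}$ by difference quotients, and \eqref{eq:lipU}, we have $U_\varpi\in W^{1,p}(D,\n)$ for almost every $\varpi$, and $\int_\Xi\int_D|DU_\varpi|^p\dif\varpi\le C\,\G(u,\Omega)$. By \eqref{eq:traceU}, the trace of $U_\varpi$ is $u(\cdot+h)$ for almost every $\varpi$. We choose such a $\varpi$ for which the energy is at most its mean. Since $r_0\ge2$, the map $U(x,t)=U_\varpi(x-h,t)$ is defined on $(-1,1)^n\times(0,1)$, and it has the required properties.
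\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Proposition \ref{pr:necessary} gives $\G(u)\le C\E(u)$. Conversely, if $\G(u)<\infty$, we let $R\to\infty$ in Proposition \ref{pr:sufficient}. A subsequence of the extensions converges weakly in $W^{1,p}$ on bounded sets and almost everywhere. The limit takes its values in $\n$, has the trace $u$, and has energy at most $C\G(u)$.

The range of each $\iota\in\mathcal I$ is contained in at least one and at most $2^n$ coordinate subspaces $P$ of dimension $\ell$. By Tonelli's theorem, $\G(u)$ is therefore comparable to $\sum_P\int_{P^\perp}\G(u|_{a+P})\dif a$. Since $p<\ell+1$, the first part of the proof applies to each slice, and shows that this sum is comparable to $\mathcal S_\ell(u)$.
\end{proof}

\section{The case of integer exponents}

In this section $p=k$ is an integer with $2\le k\le n-1$, and constants depend only on $m$ and $k$. We deduce Theorem \ref{th:integer} from the failure of a linear estimate for a polyhedral target.

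\begin{proposition}\label{pr:counter}
There exist a compact connected polyhedron $K$ in a product $\R^{\nu'}/\Z^{\nu'}\times\R^k$, a point $o\in K$ and a constant $C$ with the following property. For every $M\ge1$, there are a number $E\ge1$ and a Lipschitz map $u\colon\R^n\to K$, equal to $o$ outside $[-2,3]^n$, such that:
\begin{enumerate}[label=(\alph*)]
\item the restriction of $u$ to almost every hyperplane $\{x_i=c\}$, for $1\le i\le n$, has an extension into $K$ of energy at most $CE$;
\item every $U\in W^{1,k}((0,1)^m,K)$ with trace $u$ on $(0,1)^n\times\{0\}$ has energy at least $ME$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:integer}]
The polyhedron $K$ is a Lipschitz retract of one of its neighborhoods. Take a smooth function $\varrho$, equal to $1$ on $K$, with $0$ as a regular value, and such that $\{\varrho\ge0\}$ is a compact subset of this neighborhood. Let $\n$ be the component of $\{(z,s):s^2=\varrho(z)\}$ that contains $K\times\{1\}\simeq K$. It is a compact manifold with a Lipschitz retraction onto $K$. Hence, for maps with values in $K$, the extension energies into $K$ and into $\n$ are comparable.

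Let $u_i$ and $E_i$ be given by Proposition \ref{pr:counter} with $M=2^i$, and define $\lambda_i$ by $\lambda_i^{m-k}E_i=2^{-i}$. Then $\sum_i\lambda_i<\infty$. We can thus place cubes $a_i+\lambda_i[-2,3]^n$ along the diagonal of a bounded cube, with pairwise disjoint projections on every axis. Let $u(x)=u_i((x-a_i)/\lambda_i)$ on these cubes, and $u=o$ elsewhere. Each hyperplane $\{x_l=c\}$ meets at most one cube, so that $\mathcal S_{m-2}(u)\le C\sum_i\lambda_i\lambda_i^{n-k}E_i<\infty$. On the other hand, any extension of $u$ into $K$ has energy at least $\sum_i\lambda_i^{m-k}2^iE_i=\infty$.
\end{proof}

The rest of this section proves Proposition \ref{pr:counter}. We write $x=(x',x'')\in\R^{k-1}\times\R^J$, where $J=\{k,\dots,n\}$. The target will offer, for each $j\in J$, a way of extending a rapidly oscillating map of $x'$, available only where a $j$--th additional coordinate is constant. On a hyperplane, one of these ways can be used at all scales, whereas none can be on the whole space.

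\subsection{The target}
Let $\Gamma\subset\R^k$ be the set of points with at least one integer coordinate. In $\R^k\times\R^k\times Q$, with coordinates $(v',v'',w)$, consider the set
\[
 X=(\Gamma\times\Gamma\times\partial Q)\cup\{v'-v''\in\Z^k,\ w=0\}\cup\{v'-w\in\Z^k,\ v''\in\Z^k\}.
\]
Its section $X_0=X\cap\{w=0\}$ satisfies $2X_0\subset X_0$. Let $\widetilde K$ be the set of points $((v_j)_{j\in J},w,(y_j)_{j\in J})$ in $(\R^{2k})^J\times Q\times\R^J$ for which one of the following holds:
\begin{itemize}
\item $w\in\partial Q$, and $v_l\in\Z^{2k}$ for every $l\in J$;
\item for some $j\in J$, we have $(v_j,w)\in X$, $y_j\in\Z$, and $v_l\in\Z^{2k}$ for every $l\ne j$.
\end{itemize}
We let $K$ be the quotient of $\widetilde K$ by the integer translations in $v$ and $y$, and $o$ the class of the origin.

For an $\R^k$--valued map $v$, put $\theta(v)=v^1\dif v^2\wedge\dots\wedge\dif v^k$. If $v\in W^{1,k}$, then $\mathrm d\theta(v)=\mathrm dv^1\wedge\dots\wedge\dif v^k$ in the sense of distributions. Given a map $(V,W,Y)$ of class $W^{1,k}$ with values in $\widetilde K$, we write $V_j=(V_j',V_j'')$ and $\zeta_j=\theta(V_j')-\theta(V_j'')$. The set $\widetilde K$ is a countable union of convex polyhedra, and the derivative of the map is tangent to each of them almost everywhere on its preimage. The form $\mathrm d\theta(v')-\mathrm d\theta(v'')-\mathrm d\theta(w)$ vanishes on each piece of $X$. We therefore have, componentwise and almost everywhere,
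\begin{equation}\label{eq:relations}
 \sum_{j\in J}\mathrm d\zeta_j=\mathrm d\theta(W),\qquad \mathrm dV_j\wedge\mathrm dY_j=0,\qquad \mathrm dV_j\wedge\mathrm dV_l=0\quad(l\ne j).
\end{equation}

Fix a $\Z^{k-1}$--periodic Lipschitz map $F\colon\R^{k-1}\to\partial Q$ that vanishes at all points with an integer coordinate and has degree one, so that $\int_{[0,1]^{k-1}}\theta(F)=1$.

\begin{lemma}\label{le:cascade}
For every $\eps>0$, there exists a Lipschitz map $\Psi\colon\R^{k-1}\times[0,\infty)\to X$ such that $\Psi(s,0)=(0,0,F(s/\eps))$ and $|D\Psi(s,t)|^k\le C\eps^{1-k}/(t+\eps)$.
\end{lemma}

\begin{proof}
The group $\pi_{k-1}(\Gamma)$ is generated by the positively oriented boundaries of the unit cubes of the grid, joined to the origin by arbitrary paths. We write it additively, even for $k=2$. If $\gamma$ and $\gamma'$ are two such generators, then $(\gamma,\gamma')\in\pi_{k-1}(\Gamma\times\Gamma)$ is represented by the boundary of a cube in $\{v'-v''\in\Z^k\}$, so it is trivial in $X_0$. Hence $(0,\gamma')=-(\gamma,0)$ in $\pi_{k-1}(X_0)$, and this class does not depend on $\gamma'$. It follows that the class in $X_0$ of a sphere in $\{0\}\times\Gamma$ depends only on the signed number of generators, which is the integral of $\theta$.

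This integral over $[0,1]^{k-1}$ equals $2^{k(k-1)}$ for both $F(2^k\cdot)$ and $2^{k-1}F$. There is thus a homotopy $H$ in $X_0$ from $(0,F(2^k\cdot),0)$ to $(0,2^{k-1}F,0)$, constant on $\partial[0,1]^{k-1}$. The third piece of $X$ shows in the same way that $(0,0,[F])=-([F],0,0)=(0,[F],0)$ in $\pi_{k-1}(X)$. This gives a homotopy $H_*$ in $X$ from $(0,0,F)$ to $(0,F,0)$. Both homotopies lie in finite polyhedra, so they can be taken Lipschitz, and we extend them periodically.

With $s_i=2^{ki}\eps$, we set $\Psi(s,t)=H_*(s/\eps,t/\eps)$ for $t\le s_0$, and
\[
 \Psi(s,t)=2^{(k-1)i}H\Bigl(\frac s{s_{i+1}},\frac{t-s_i}{s_{i+1}-s_i}\Bigr)\qquad\text{for }s_i\le t\le s_{i+1}.
\]
The pieces agree at $t=s_i$, where they equal $(0,2^{(k-1)i}F(s/s_i),0)$. On the $i$--th layer, $|D\Psi|^k\le C2^{k(k-1)i}s_i^{-k}=C\eps^{1-k}/s_i$.
\end{proof}

\subsection{The boundary map and the extension of its slices}
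The map depends on a number $a\ge1$ and on integers $b\ge a^k$ and $N\ge1$, which will be chosen in this order. We put
\[
 \rho_q=2^{-bq},\qquad\eps=2^{-2bN},\qquad E=\eps^{1-k}bN,
\]
and, for $t\ge0$,
\[
 f(s,t)=a\,\eps^{\frac1k-1}\sum_{q=1}^N\rho_q^{1-\frac1k}\sin\Bigl(\frac{\pi s}{\rho_q}\Bigr)\Bigl(1-\frac t{\rho_q}\Bigr)_+\quad\text{if }0\le s\le1,
\]
with $f(s,t)=0$ for the other values of $s$. The nonincreasing function
\[
 g(t)=\eps^{\frac1k-1}\Bigl((t+\eps)^{-\frac1k}+a\sum_{1\le q\le N,\ \rho_q\ge t}\rho_q^{-\frac1k}\Bigr)
\]
satisfies $|f|+|Df|+|D\Psi|\le Cg(t)$. Since the sum is controlled by its largest term,
\begin{equation}\label{eq:g}
 \int_0^1g^k\le C\eps^{1-k}\bigl(\log(1/\eps)+a^kN\bigr)\le CE .
\end{equation}

Let $\vartheta(s)=\min(s,2-s)_+$. Fix Lipschitz functions $\eta\colon\R^J\to[0,1]$ and $\chi\colon\R^n\to[0,1]$ such that $\eta=1$ on $[0,1]^J$, $\eta=0$ outside $(-1,2)^J$, $\chi=1$ on $[-1,2]^n$ and $\chi=0$ outside $(-2,3)^n$. We define $u$ as the class in $K$ of the map with the components
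\[
 v=0,\qquad w=F(\phi/\eps),\qquad y_j=\chi(x)f(x_j,0),
 \qquad\text{where }\phi(x)=\eta(x'')\bigl(\vartheta(x_1),\dots,\vartheta(x_{k-1})\bigr).
\]

\begin{proof}[Proof of Proposition \ref{pr:counter}\,(a)]
Let $P=\{x_i=c\}$ with $c\notin\Z$. The hyperplanes $\{x_l=s\}$, with $l\ne i$ and $s\in\{-1,0,1,2\}$, cut $P$ into finitely many closed boxes, some of them unbounded. On each box, either some $y_j$ or some component of $\phi$ is constant. Indeed, on a box not contained in $[-1,2]^n$, a component of $\phi$ vanishes. On a box contained in $[-1,2]^n$, the function $y_i$ is constant if $i\in J$, and $y_j=0$ if $x_j\notin(0,1)$ on the box. In the remaining case, $i<k$ and $\eta=1$, so that $\phi_i$ is constant.

We extend $u$ over each box $S$. If $y_j$ is constant on $S$, we move it linearly to the nearest integer for $0\le t\le\eps$ and keep it fixed afterwards. We then take $(v_j,w)=\Psi(\phi(x),(t-\eps)_+)$, and $v_l=0$, $y_l=\chi(x)f(x_l,t)$ for $l\ne j$. If a component of $\phi$ is constant on $S$, we move it to the nearest multiple of $\eps$ for $0\le t\le\eps$, after which $w=0$. We then take $v=0$ and $y_l=\chi(x)f(x_l,t)$ for all $l$. In both cases we get a Lipschitz map $U_S\colon S\times[0,1]\to K$ with $U_S(\cdot,0)=u$ and $|DU_S|\le Cg(t)$.

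Let $\delta(x)$ be the distance from $x$ to the cutting hyperplanes. The formula
\[
 U(x,t)=U_S\bigl(x,\min(t,\delta(x),1)\bigr),\qquad x\in S,
\]
defines a Lipschitz extension of $u|_P$ with $|DU|\le Cg(\min(t,\delta(x),1))$. Let $R=3\sqrt n$, and consider half-balls in $P\times[0,\infty)$ centered at the point of $P$ nearest to the origin. By \eqref{eq:g}, the energy of $U$ in the half-ball of radius $2R$ is at most $CE$. The same is then true on a half-sphere of some radius $R'\in(R,2R)$.

We keep $U$ inside this half-sphere and set $U=o$ outside the half-ball of radius $3R$. The half-shell in between is bi-Lipschitz equivalent to a ball of dimension $n$. On its boundary we prescribe $U$ on the inner half-sphere and $o$ elsewhere, which is consistent with $u=o$ on the flat part. Since $k<n$, the homogeneous extension of this boundary map has energy at most $CE$.
\end{proof}

\subsection{The lower bound}
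The main ingredient is a rigidity property of the limits of rescaled extensions. For $L\ge1$, let $D_L=(0,L)^{k-1}\times(0,1)^J$. Fix $\varphi\in C_c^\infty((0,L)^{k-1})$ with $\int\varphi=1$ and $|D\varphi|\le CL^{-k}$. The \emph{flux} of an integrable $(k-1)$--form $\zeta$ on $D_L$ is the function
\[
 \Fl\zeta(x'')=\int\varphi(x')\,\zeta(x',x'')[e_1,\dots,e_{k-1}]\dif x' .
\]
If $\zeta$ is closed, an integration by parts in $x'$ gives
\begin{equation}\label{eq:flux}
 \int_{(0,1)^J}|D\Fl\zeta|\le\frac CL\fint_{D_L}|\zeta| .
\end{equation}
For maps $V_j\colon D_L\to\R^{2k}$ and $Y_j\colon D_L\to\R$, and for $0<\tau\le1$, we put
\[
 R_j=\bigl(|Y_j-a\sin\pi x_j|-1\bigr)_+,\qquad
 \mathcal H_\tau(V,Y)=\fint_{D_L}\tau|D(V,Y)|^k+\tau^{1-k}\Bigl(|V|^k+\sum_jR_j^k\Bigr).
\]

\begin{lemma}\label{le:rigidity}
Given $B,L\ge1$, there exists $a\ge1$ with the following property. If $V,Y\in W^{1,k}(D_L)$ satisfy \eqref{eq:relations} with $W=0$, and if $\mathcal H_\tau(V,Y)\le B$ for some $\tau\in(0,1]$, then $\int_{(0,1)^J}|\Fl\zeta_j|\le CB/L$ for every $j\in J$.
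\end{lemma}

\begin{proof}
At a point where $\mathrm d\zeta_j\ne0$, two components of $V_j$ have linearly independent differentials, because $k\ge2$. The last relation in \eqref{eq:relations} then forces $DV_l=0$ for all $l\ne j$, which contradicts the first relation. Thus every $\zeta_j$ is closed.

We claim that $\psi(Y_j)\zeta_j$ is also closed whenever $\psi$ is bounded, smooth and Lipschitz. Let $v$ be $V_j'$ or $V_j''$, and let $T$ be a truncation. Then $\psi(Y_j)T(v^1)\in W^{1,k}$. Since $\mathrm dY_j\wedge\mathrm dv^2=0$,
\[
 \mathrm d\bigl(\psi(Y_j)T(v^1)\dif v^2\wedge\dots\wedge\dif v^k\bigr)=\psi(Y_j)T'(v^1)\dif\theta(v).
\]
Letting the level of truncation tend to infinity, we obtain $\mathrm d(\psi(Y_j)\zeta_j)=\psi(Y_j)\dif\zeta_j=0$. Note also that $\fint_{D_L}|\zeta_j|\le C\fint_{D_L}|V||DV|^{k-1}\le CB$, by Young's inequality.

For $x''$ outside a set of measure $1/20$, the mean of $\tau|DY|^k+\tau^{1-k}R_j^k$ over $x'\in(0,L)^{k-1}$ is at most $20B$. Morrey's inequality on $(k-1)$--dimensional cubes of side $\tau$ then gives $\sup_{x'}R_j^k\le CBL^{k-1}$. We choose $a$ so large that this implies $|Y_j-a\sin\pi x_j|\le a/8$ for all $x'$.

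Take $\psi\colon\R\to[0,1]$ with $\psi=0$ on $(-\infty,3a/8]$ and $\psi=1$ on $[5a/8,\infty)$. The subsets $\{\sin\pi x_j\le1/4\}$ and $\{\sin\pi x_j\ge3/4\}$ of $(0,1)^J$ both have measure greater than $3/20$. Hence the flux of each of the closed forms $\psi(Y_j)\zeta_j$ and $(1-\psi(Y_j))\zeta_j$ vanishes on a set of measure at least $1/10$. By \eqref{eq:flux} and the Poincar\'e inequality, each of these fluxes has an $L^1$ norm at most $CB/L$. Their sum is $\Fl\zeta_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:counter}\,(b)]
Given $M$, we put $B=C_1M$ and choose a power of two $L\ge C_2B$, where the constants $C_1$ and $C_2$ are specified below. We then take $a$ from Lemma \ref{le:rigidity}, and an integer $b\ge a^k$ so large that $2^b\ge L$ and
\begin{equation}\label{eq:b}
 a\sum_{q\ge1}\bigl(2^{-bq(1-1/k)}+\pi2^{-bq/k}\bigr)\le1 .
\end{equation}
We show that (b) holds when $N$ is large enough. Suppose instead that, for arbitrarily large $N$, there is an extension $U$ with energy less than $ME$.

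\smallskip
\textsc{Step 1. Choice of a height and of a box.}
On $(0,1)^n$, the map $u$ has the components $v=0$, $w=F(x'/\eps)$ and $y_j=f(x_j,0)$. Since $k\ge2$, maps in $W^{1,k}$ from a cube to a torus have liftings in $W^{1,k}$, and integer-valued functions in $W^{1-1/k,k}$ on a cube are constant \cite{BBM}. We can therefore lift $U$ to a map $(V,W,Y)$ into $\widetilde K$ whose trace has these same components. We extend it to $t<0$ by its trace. Define
\begin{gather*}
 e(x,t)=|D(V,W,Y)|^k+t^{-k}\Bigl(|V|^k+\sum_j|Y_j-f(x_j,0)|^k\Bigr),\\
 \tilde e(x,t)=e(x,t)+t^{-1-\frac1k}\int_0^ts^{\frac1k}e(x,s)\dif s .
\end{gather*}
By Hardy's inequality and Fubini's theorem, $\int_{(0,1)^m}\tilde e\le CME$. The interval $(\rho_{N+1},\rho_1)$ has measure $bN\log2$ with respect to $\dif t/t$. We fix $C_1$ so that, for $t$ in a subset of positive measure of this interval,
\[
 t\int_{(0,1)^n}\tilde e(x,t)\dif x\le B\eps^{1-k}.
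\]
We choose such a height $t_0$ outside a null set, so that the slice at $t_0$ is of class $W^{1,k}$ and satisfies \eqref{eq:relations}, and so that Stokes' formula holds up to this height in Step 3. Let $q\in\{1,\dots,N\}$ be such that $\rho_{q+1}<t_0\le\rho_q$, and write $\rho=\rho_q$. The cube $(0,1)^n$ is tiled by translates of $\rho D_L$. On one of them, say $x^0+\rho D_L$ with $x^0\in\rho\Z^n$, the mean of $t_0\tilde e(\cdot,t_0)$ is at most $B\eps^{1-k}$.

\smallskip
\textsc{Step 2. Rescaling.}
Put $\mu=(\rho/\eps)^{1-1/k}\ge2^{bN/2}$ and $\tau=t_0/\rho\in(2^{-b},1]$. We replace $(V,W,Y)$ by
\[
 (x,t)\mapsto\mu^{-1}(V,W,Y)(x^0+\rho x,\rho t).
\]
The trace of $Y_j$ becomes $a\sum_{q'}(\rho_{q'}/\rho)^{1-1/k}\sin(\pi(x_j^0+\rho x_j)/\rho_{q'})$. The term $q'=q$ equals $\pm a\sin\pi x_j$. By \eqref{eq:b}, the sum of the other terms differs from a constant by at most $1$ for $x_j\in(0,1)$. We subtract this constant from $Y_j$, and change the sign of $Y_j$ if necessary. The relations \eqref{eq:relations} are preserved by all these operations. We now have $|W|\le C/\mu$, and the choices made in Step 1 give
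\begin{gather}
 \mathcal H_\tau\bigl(V(\cdot,\tau),Y(\cdot,\tau)\bigr)\le B,\qquad\tau\fint_{D_L}|DW(\cdot,\tau)|^k\le B,\label{eq:slice}\\
 \int_0^\tau s^{\frac1k}\fint_{D_L}\Bigl(|D(V,W)|^k+\frac{|V|^k}{s^k}\Bigr)\dif s\le B.\label{eq:layer}
\end{gather}

\smallskip
\textsc{Step 3. Conservation of the flux.}
By \eqref{eq:relations}, the form $\zeta=\sum_j\zeta_j-\theta(W)$ is closed on $D_L\times(-1,\tau)$. Stokes' formula in the variables $(x',t)$ gives
\begin{align*}
 \Bigl|\int_{(0,1)^J}\Fl\zeta|_{t=\tau}-\Fl\zeta|_{t=0}\Bigr|
 &\le\frac CL\int_0^\tau\fint_{D_L}\bigl(|V||DV|^{k-1}+\mu^{-1}|DW|^{k-1}\bigr)\dif s\\
 &\le\frac{CB}L .
\end{align*}
Here we used \eqref{eq:layer}, with Young's inequality for the first term, and with H\"older's inequality and $\int_0^1s^{-(k-1)/k}\dif s<\infty$ for the second.

At $t=0$ we have $V=0$ and $W=\mu^{-1}F(\rho x'/\eps)$. Since $\mu^k=(\rho/\eps)^{k-1}$, the coefficient $\theta(W)[e_1,\dots,e_{k-1}]$ is a periodic function of $x'$ with period $\eps/\rho$ and mean $1$, bounded independently of $N$. Thus $\Fl\zeta|_{t=0}\to-1$ as $N\to\infty$. At $t=\tau$, the form $\theta(W)$ tends to $0$ in $L^1(D_L)$ by \eqref{eq:slice}. Therefore, at the height $\tau$,
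\begin{equation}\label{eq:oneflux}
 \limsup_{N\to\infty}\Bigl|1+\sum_{j\in J}\int_{(0,1)^J}\Fl\zeta_j\Bigr|\le\frac{CB}L .
\end{equation}

\smallskip
\textsc{Conclusion.}
The numbers $a$, $b$, $B$ and $L$ do not depend on $N$, and $\tau>2^{-b}$. By \eqref{eq:slice}, along a subsequence $\tau$ converges to some $\tau_*>0$, and the slices of $(V,W,Y)$ at the height $\tau$ converge weakly in $W^{1,k}(D_L)$ and strongly in $L^k(D_L)$ to some $(V_*,0,Y_*)$. The minors of order at most $k$ converge in the sense of distributions, and those of order $k-1$ converge weakly in $L^{k/(k-1)}$. Hence the limit satisfies \eqref{eq:relations} with $W=0$, and the forms $\zeta_j$ converge weakly in $L^1$ to those of $V_*$. By lower semicontinuity, $\mathcal H_{\tau_*}(V_*,Y_*)\le B$. Lemma \ref{le:rigidity} and \eqref{eq:oneflux} now give $1\le CB/L$. This is a contradiction if $C_2$ has been taken larger than this last constant.
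\end{proof}

\section{The global case}

We use two results of \cite{VS2}. The first one \cite[Theorem 1.1]{VS2} states that if $(G_j)$ is a finite open cover of $\partial\m$, then the least energy of an extension of $u$ to $\partial\m\times[0,1)$ is at most a constant times the sum of the least energies of extensions of the maps $u|_{G_j}$ to $G_j\times[0,1)$. The constant depends only on the cover and on $p$. The second one \cite[Theorem 1.4]{VS2}, which goes back to Isobe \cite{Is}, states that $u$ is the trace of a map in $\dot W^{1,p}(\m,\n)$ if and only if it is the trace of a map in $\dot W^{1,p}(\partial\m\times[0,1),\n)$ and satisfies condition (b) of Theorem \ref{th:global}.

\begin{proof}[Proof of Theorem \ref{th:global}]
By the second result, it suffices to prove the last assertion of the theorem. Given an extension of $u$ to $\partial\m\times[0,1)$, we compose it with $\varphi_i$ and rescale the vertical variable. Proposition \ref{pr:necessary} then bounds each $\G(u\circ\varphi_i,\Omega_i)$ by a multiple of its energy.

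Conversely, by compactness, $\partial\m$ is covered by finitely many open sets of the form $G_j=\varphi_i(a+(-R,R)^n)$, with $a+(-30R,30R)^n\subset\Omega_i$. After a vertical rescaling, Proposition \ref{pr:sufficient} gives an extension of $u|_{G_j}$ to $G_j\times[0,1)$ of energy at most $C\G(u\circ\varphi_i,\Omega_i)$. The first result glues these extensions with the required estimate.
\end{proof}

\end{document}
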